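\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cl}{\overline}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
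\newtheorem{maindef}[mainthm]{Definition}
\newtheorem{mainrem}[mainthm]{Remark}

\title{Frobenius splitting of spaces of maps to hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a nonsingular form of degree $d$ in $n$ variables over a field of characteristic $p>d$, and suppose that $n\ge (2d)^{r+1}p/(p-d+1)$. We prove that for every $e$, the solutions of $f=0$ in polynomials of degree at most $e$ in $r$ variables form a strongly $F$-regular complete intersection. The exponent $r+1$ is optimal. Over any finite field of characteristic $p$, we show that $f$ represents every polynomial of degree at most $de$ by polynomials of degree at most $e$. We then reduce modulo primes to treat characteristic zero. For every smooth hypersurface $X$ in a similar range, the spaces of maps $\P^r\to X$ have canonical singularities and are rationally connected, and $X$ satisfies an $r$-dimensional analog of rational simple connectedness.
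\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $k$ be a field, and let $X\subset \P^{n-1}_k$ be a smooth hypersurface defined by a form $f$ of degree $d\ge 2$. Write $k[t]_{\le e}$ for the space of polynomials of degree at most $e$ in $t=(t_1,\dots,t_r)$. Substitution into $f$ defines a morphism of affine spaces
$$\Phi_e:\ (k[t]_{\le e})^n\longrightarrow k[t]_{\le de}.$$
Its zero fiber $\mM_e$ is a cone, whose projectivization $\mQ_e$ contains the scheme $\Mor_e(\P^r,X)$ of maps of degree $e$ as an open subscheme. Equations of this kind are the ones counted in the theorem of Tsen and Lang \cite{La}. In particular, the inequality $n>d^{r+1}$, under which Lang finds zeros of forms over $\F_q(t_1,\dots,t_r)$, says that for large $e$ the scheme $\mQ_e$ has the numerical invariants of a Fano complete intersection. The problem that we consider is whether, in a range of this size and for \emph{every} smooth $X$, the scheme $\mQ_e$ really is a Fano variety with mild singularities.

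Most of what is known concerns $r=1$. For a general complex hypersurface, spaces of rational curves were shown to be irreducible by Harris--Roth--Starr \cite{HRS} and Riedl--Yang \cite{RY}. Starr \cite{Sta} proved that they have canonical singularities when $e$ is small compared with $n$, and de Jong--Starr \cite{dJS} proved rational simple connectedness of complete intersections in a quadratic range. For an arbitrary smooth $X$, irreducibility is due to Browning--Vishe \cite{BV} and Browning--Sawin \cite{BS}, and Glas--Hase-Liu \cite{GH} show that the singularities are terminal in characteristic zero. These three papers use the circle method and need $n$ to be exponentially large in $d$. For general $r$ and $e=1$, irreducibility in characteristic zero is a theorem of Beheshti--Riedl \cite{BR}.

In this paper we solve the problem for all $r$ and $e$, up to a factor that depends only on $r$ when the characteristic is zero or at least $2d-2$. We work in characteristic $p$, where the appropriate notion of mild singularities is strong $F$-regularity, and we obtain characteristic zero as a consequence. It costs nothing to allow systems of forms. So let $f=(f_1,\dots,f_c)$ be forms in $n$ variables of degrees $d_1,\dots,d_c\ge1$, with $d=\max d_j\ge2$. Define $X$, $\Phi_e$, $\mM_e$ and $\mQ_e$ as above, and put
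$$D=d_1^{\,r+1}+\dots+d_c^{\,r+1}.$$

\begin{maindef}
The (Birch) rank $\rk(f)$ is the least codimension in $\A^n_{\cl k}$ of the locus $\nabla g=0$, where $g$ runs over the nontrivial $\cl k$-linear combinations of those $f_j$ that have a common degree.
\end{maindef}

If the characteristic is zero or larger than $d$, Euler's identity shows that a smooth hypersurface has rank $n$, and that a smooth complete intersection has rank at least $n-c+1$. Our main result is the following.

\begin{mainthm}[Theorem \ref{thm:main} (1)]\label{A}
Suppose that $k$ has characteristic $p>d$ and that
\begin{equation}\label{eq:bound}
\rk(f)\ \ge\ 2^{r+1}D\cdot\frac{p}{p-d+1}.
\end{equation}
Then for every $e\ge 0$ the morphism $\Phi_e$ is flat and surjective, and its geometric fibers are integral and strongly $F$-regular.
\end{mainthm}

The factor $p/(p-d+1)$ is at most $2$ when $p\ge 2d-2$, and it never exceeds $(d+1)/2$. The same proof applies to the jet schemes of the cone over $X$, whose $F$-singularities were studied for a general form by Ishii--Sannai--Watanabe \cite{ISW}. For $r=0$, it gives a counterpart in characteristic $p$, with an explicit bound, of the theorem of Kazhdan--Ziegler \cite{KZ} that systems of high rank have rational singularities.

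The splitting that we construct also produces points over finite fields, however small. This gives an inhomogeneous version of the Tsen--Lang theorem for forms with constant coefficients.

\begin{mainthm}[Theorem \ref{thm:main} (2)]\label{B}
Let $k$ be a finite field of characteristic $p>d$, and assume \eqref{eq:bound}. For every $e\ge0$ and all $b_j\in k[t_1,\dots,t_r]$ with $\deg b_j\le d_je$, there are $x_1,\dots,x_n\in k[t_1,\dots,t_r]$ of degree at most $e$ such that
$$f_j(x_1,\dots,x_n)=b_j\qquad(1\le j\le c).$$
\end{mainthm}

For $r=1$, such equations are accessible to the circle method when the rank is exponentially large in $d$; see Lee \cite{Le}.

Let us describe the proof. Write $x=\sum_v x_vt^v$. A Gr\"obner degeneration, attached to the sorting triangulation \cite[Chapter 14]{Stu}, replaces each coefficient of $f_j(x)$ by a single polar form $P_a$ of $f_j$, which involves only neighboring vectors $x_v$. By Fedder's criterion \cite{Fe}, we must show that $\prod_a P_a^{p-1}$ is nonzero modulo the $p$-th powers of the variables. We differentiate a minimal monomial in the $P_a$ that vanishes, and obtain a nonzero element killed by a Jacobian ideal. This device was used for isolated singularities by Fedder--Watanabe \cite{FW} and Bhatt--Singh \cite{BhS}, and for complete intersections by Canton \cite{Ca}. It cannot be applied to our system as a whole, because the degree of the product grows with $e$, whereas the codimension of the singular locus stays bounded. We therefore differentiate in only one vector $x_v$, and measure degrees only in the neighbors of $v$. The Jacobian matrix that arises has bounded size, and it degenerates in the generic codimension. The Eagon--Northcott complex then gives a contradiction that is uniform in $e$.

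\begin{mainrem}
The exponent $r+1$ in Theorem \ref{A} cannot be lowered. If $\mM_e$ is $F$-pure of the expected dimension, then Fedder's criterion forces $\sum_jd_j\binom{d_je+r}{r}\le n\binom{e+r}{r}$, and letting $e\to\infty$ gives $n\ge D$. Some hypothesis on $p$ is also needed: if $p<d$ and $p\nmid d$, then the Fermat form is nonsingular, but its cone is not $F$-pure for any $n$. We do not determine the best constant in \eqref{eq:bound}.
\end{mainrem}

Next we turn to characteristic zero.

\begin{mainthm}[Theorem \ref{thm:zero}]\label{C}
Let $k$ be algebraically closed of characteristic zero, and suppose that $\rk(f)>2^{r+1}D$. Then for every $e$, the scheme $\mQ_e$ is a Fano complete intersection with canonical singularities. Its open subscheme $\Mor_e(\P^r,X)$ is dense and rationally connected.
\end{mainthm}

Rational simple connectedness asks that the rational curves through two general points form a rationally connected space. The Tsen--Lang theorem suggests that a higher-dimensional analog should hold when $n$ is of size $d^{r+1}$. There is no standard definition of such an analog, and we prove the following cubical version. Let $\square=(\P^1)^r$, and let $\partial\square$ be the divisor on which some coordinate is $0$ or $\infty$. Let $\mC_e$ (resp. $\mB_e$) be the scheme of $n$-tuples of sections of $\mathcal O(e,\dots,e)$ on $\square$ (resp. on $\partial\square$) that satisfy $f=0$.

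\begin{mainthm}[Theorem \ref{thm:cube}]\label{D}
Let $k$ be algebraically closed of characteristic zero, let $r\ge1$ and $e\ge2$, and suppose that $\rk(f)>2^r(3^r+1)D$. Then $\mC_e$ and $\mB_e$ are integral, the restriction map $\mC_e\to\mB_e$ is dominant, and its geometric generic fiber is integral and rationally connected.
\end{mainthm}

\subsection{Organization of the paper}

Section \ref{sec:F} collects what we need on Frobenius splittings, and proves a degree bound for elements killed by a determinantal ideal. Section \ref{sec:polar} introduces polar systems and the degeneration that produces them. In Section \ref{sec:main} we state the main theorem and reduce it to Proposition \ref{prop:main}, which is proved in Section \ref{sec:proof}. Section \ref{sec:zero} passes to characteristic zero and contains the proofs of Theorems \ref{C} and \ref{D}.

\section{Frobenius splittings}\label{sec:F}

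In this section $k$ is algebraically closed of characteristic $p$, and $q$ denotes a power of $p$. We let $S=k[z_1,\dots,z_N]$ and $\fm=(z_1,\dots,z_N)$. The ideal $\fm^{[q]}=(z_1^q,\dots,z_N^q)$ is preserved by linear changes of variables, and $\fm^{[p]}$ is preserved by all derivations.

\subsection{Strong $F$-regularity}

Let $T$ be a local ring essentially of finite type over $k$. We say that $h\in T$ \emph{splits} if for some $q>1$ there is an additive map $\psi:T\to T$ with $\psi(a^qb)=a\psi(b)$ and $\psi(h)=1$. In that case $a=\psi(a^qh)$ for all $a$, so $T$ is reduced and $h$ is a nonzerodivisor. The ring $T$ is \emph{strongly $F$-regular} if every element outside its minimal primes splits. A scheme is strongly $F$-regular if all its local rings are.

\begin{theorem}[Hochster--Huneke]\label{thm:HH} \indent
\begin{enumerate}
\item If $h\in T$ splits and $T[1/h]$ is regular, then $T$ is strongly $F$-regular.
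\item Strongly $F$-regular rings are normal, and the property passes to subrings that are direct summands. The strongly $F$-regular locus of a $k$-scheme of finite type is open.
\item If $T$ is Gorenstein, $u$ is a nonzerodivisor in its maximal ideal, and $T/u$ is strongly $F$-regular, then so is $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Theorems 3.1 and 3.3]{HH1} and \cite[Corollary 4.7]{HH2}.
\end{proof}

The second part of the next lemma is the easy half of Fedder's criterion.

\begin{lemma}\label{lem:Fedder} \indent
\begin{enumerate}
\item If $g_0,\dots,g_{\nu-1}\notin\fm^{[p]}$, then $\prod_i g_i^{p^i}\notin\fm^{[p^\nu]}$.
\item Let $P_1,\dots,P_l\in\fm$ and $h\in S$. If $h\,(P_1\cdots P_l)^{q-1}\notin\fm^{[q]}$ for some $q>1$, then $h$ splits in $S_\fm/(P_1,\dots,P_l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Frobenius is flat on $S$. So for $g\notin\fm^{[q]}$ we have $(\fm^{[pq]}:g^p)=(\fm^{[q]}:g)^{[p]}\subset\fm^{[p]}$, and (1) follows by induction on $\nu$.

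For (2), put $P=P_1\cdots P_l$. The element $hP^{q-1}$ is part of a basis of $S_\fm$ over $S_\fm^q$. Hence there is an additive $\varphi:S_\fm\to S_\fm$ with $\varphi(a^qb)=a\varphi(b)$ and $\varphi(hP^{q-1})=1$. The map $b\mapsto\varphi(P^{q-1}b)$ preserves each ideal $(P_i)$, so it descends to the quotient.
\end{proof}

\subsection{Annihilators of determinantal ideals}

\begin{lemma}\label{lem:EN}
Let $1\le R\le B$. Consider an $R\times B$ matrix over $S$, each row of which consists of forms of a common degree at most $\delta$. Suppose that its ideal $I$ of $R\times R$ minors has height at least $B-R+1$. If $g\notin\fm^{[p]}$ is a form with $Ig\subset\fm^{[p]}$, then
$$\deg g\ \ge\ (B-R+1)p-B\delta .$$
\end{lemma}

\begin{proof}
The existence of $g$ shows that $I\neq S$. Put $\rho=B-R+1$. Then $I$ has height exactly $\rho$, and the Eagon--Northcott complex is a graded free resolution of $S/I$ of length $\rho$ \cite[Theorem A2.10]{Ei}. For $1\le i\le\rho$, its $i$-th term is generated in degrees at most $(R+i-1)\delta\le B\delta$.

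In particular $S/I$ is Cohen--Macaulay of dimension $N-\rho$. After a linear change of variables, $z_{\rho+1}^p,\dots,z_N^p$ is a regular sequence on it. Let $T$ be the Artinian quotient. Tensoring with the Koszul complex resolves $T$ by free modules generated in degrees at most $B\delta+(N-\rho)p$. So if $H(y)$ is the Hilbert series of $T$, then the polynomial $(1-y)^NH(y)$ has at most this degree. Hence $T$ vanishes in degrees larger than $B\delta+(N-\rho)p-N$.

The ring $S/\fm^{[p]}$ is Gorenstein with socle in degree $N(p-1)$. So there is a form $g'$ of degree $N(p-1)-\deg g$ with $gg'\notin\fm^{[p]}$. Then $g'\notin I+\fm^{[p]}$, and $g'$ is nonzero in $T$. Therefore
$$N(p-1)-\deg g\ \le\ B\delta+(N-\rho)p-N,$$
which is the desired inequality.
\end{proof}

\section{Polar systems}\label{sec:polar}

From now on $f=(f_1,\dots,f_c)$, $d$ and $D$ are as in the introduction. In this section the field $k$ is arbitrary. Note that $\rk(f)\le n$, since $d\ge2$.

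\subsection{Definitions}

Let $A$ be a finite set. For each $v\in A$, let $x_v=(x_{v,1},\dots,x_{v,n})$ be a block of variables. Let $S$ be the polynomial ring in these blocks and possibly finitely many further variables, and let $\fm$ be the ideal of the origin. For a form $g$ in $n$ variables and $\alpha\in\N^A$ with $|\alpha|=\deg g$, the \emph{polar} $g^{(\alpha)}$ is the part of $g(\sum_vx_v)$ that has degree $\alpha_v$ in $x_v$ for every $v$.

\begin{definition}\label{def:polar}
A \emph{polar system} is a set $\mA$ of pairs $a=(j,\alpha)$ with $1\le j\le c$, $\alpha\in\N^A$ and $|\alpha|=d_j$. We write $P_a=f_j^{(\alpha)}$.
\begin{enumerate}
\item For $v\in A$, let $\mA_v$ be the set of $(j,\alpha)\in\mA$ with $\alpha_v>0$. The \emph{star} $\st(v)\subset A$ is the union of the supports of these $\alpha$.
\item The system has \emph{load} at most $L$ if $\sum_{(j,\alpha)\in\mA}\alpha_v\le L$ for all $v$. It has \emph{valence} at most $s$ if $\#\st(v)\le s$ for all $v$.
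\item A family $(G_a)_{a\in\mA}$ in $S$ is a \emph{perturbation} of the system if the variables can be given positive integer weights, equal to some $w(v)$ on each block $x_v$, such that for $a=(j,\alpha)$ every monomial of $G_a-P_a$ has weight less than $w_a:=\sum_v\alpha_vw(v)$.
\end{enumerate}
\end{definition}

\subsection{Balanced decompositions}

Suppose now that $A\subset\Z^r$, and put $x(t)=\sum_{v\in A}x_vt^v$. The coefficient of $t^m$ in $f_j(x(t))$ is
\begin{equation}\label{eq:coef}
F_{j,m}=\sum_{\alpha}f_j^{(\alpha)},
\end{equation}
where $\alpha$ runs over the multisets of $d_j$ points of $A$ with sum $m$. For $\delta\ge1$ and $m\in\Z^r$, the \emph{balanced decomposition} of $m$ into $\delta$ parts is the multiset of the points
$$v_l=\Big(\Big\lfloor\frac{m_1+l}{\delta}\Big\rfloor,\dots,\Big\lfloor\frac{m_r+l}{\delta}\Big\rfloor\Big),\qquad 0\le l<\delta .$$
Their sum is $m$. Put $Q(y)=\sum_iy_i^2+\sum_{i<i'}(y_i-y_{i'})^2$.

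\begin{lemma}\label{lem:balanced}
Among the multisets of $\delta$ points of $\Z^r$ with sum $m$, the balanced decomposition is the only one on which the sum of the values of $Q$ is minimal.
\end{lemma}

\begin{proof}
Integers with a given sum have the least sum of squares exactly when any two of them differ by at most $1$. Apply this to the values of each of the linear forms $y_i$ and $y_i-y_{i'}$. All these sums of squares are minimal at once exactly when the difference of any two points lies in $\pm\{0,1\}^r$. The balanced decomposition has this property, so the minimizers are precisely the multisets that have it.

Such a multiset can be listed so that every coordinate is nondecreasing. The list of $i$-th coordinates then has sum $m_i$ and varies by at most $1$, which determines it.
\end{proof}

\begin{definition}
Finite subsets $A,M_1,\dots,M_c$ of $\Z^r$ are \emph{admissible} if, for every $j$ and every $m\in M_j$, the balanced decomposition of $m$ into $d_j$ parts lies in $A$.
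\end{definition}

\begin{example}\label{ex} \indent
\begin{enumerate}
\item Let $A=\{0\le y_1\le\dots\le y_r\le e\}$, and define $M_j$ in the same way with $d_je$ in place of $e$. These sets are admissible, because $y\mapsto\lfloor(y+l)/d_j\rfloor$ is nondecreasing and sends $0$ to $0$ and $d_je$ to $e$. Replacing exponents by their partial sums identifies $A$ and $M_j$ with the sets of monomials in $k[t]_{\le e}$ and $k[t]_{\le d_je}$.
\item Let $A=M_1=\dots=M_c$ be the set of monomials outside a monomial ideal of finite colength in $k[t]$. These sets are admissible, because $0\le\lfloor(y+l)/d_j\rfloor\le y$ for $y\in\N$. For $r=1$ the $F_{j,m}$ define a jet scheme of the cone over $X$.
\end{enumerate}
\end{example}

\begin{lemma}\label{lem:degeneration}
Let $A,M_1,\dots,M_c$ be admissible, and let $b_{j,m}\in k$. Then $(F_{j,m}-b_{j,m})_{j,\,m\in M_j}$ is a perturbation of a polar system of load at most $D$ and valence at most $2^{r+1}-1$.
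\end{lemma}

\begin{proof}
Attach to $(j,m)$ the pair $(j,\alpha)$, where $\alpha$ is the balanced decomposition of $m$ into $d_j$ parts. Take $w(v)=C-Q(v)$, with $C$ so large that these weights are positive. By \eqref{eq:coef} and Lemma \ref{lem:balanced}, we have a perturbation.

The star of $v$ lies in $v\pm\{0,1\}^r$, which has $2^{r+1}-1$ elements. Given $j$, $v$ and $0\le l<d_j$, exactly $d_j^{\,r}$ points $m\in\Z^r$ have $v_l=v$. Summing over $l$ and $j$ bounds the load by $D$.
\end{proof}

\section{Spaces of polynomial solutions}\label{sec:main}

\subsection{The main theorem}

By Example \ref{ex} (1), Theorems \ref{A} and \ref{B} are special cases of the following.

\begin{theorem}\label{thm:main}
Let $k$ have characteristic $p>d$, and assume \eqref{eq:bound}. Let $A,M_1,\dots,M_c$ be admissible, and let $\Phi$ be the morphism of affine spaces with components $F_{j,m}$, $m\in M_j$.
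\begin{enumerate}
\item $\Phi$ is flat and surjective, and its geometric fibers are integral and strongly $F$-regular.
\item If $k$ is finite, then $\Phi$ is surjective on $k$-points.
\end{enumerate}
\end{theorem}

\subsection{Reduction to polar systems}

The theorem rests on the next proposition, which we prove in Section \ref{sec:proof}.

\begin{proposition}\label{prop:main}
Let $k$ be algebraically closed of characteristic $p>d$. Let $\mA$ be a polar system of load at most $L$ and valence at most $s$, and suppose that
\begin{equation}\label{eq:local}
\rk(f)\,(p-d+1)\ \ge\ (s+1)Lp .
\end{equation}
Put $P=\prod_{a\in\mA}P_a$. Then
\begin{enumerate}
\item $P^{p-1}\notin\fm^{[p]}$;
\item the $P_a$ form a regular sequence in $S_\fm$, and the quotient is strongly $F$-regular.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:perturb}
Let $k$ be any field of characteristic $p>d$, and let $(G_a)$ be a perturbation of a polar system satisfying \eqref{eq:local}. Let $Z$ be the scheme defined by the $G_a$.
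\begin{enumerate}
\item $Z_{\cl k}$ is integral, strongly $F$-regular, and of codimension $\#\mA$.
\item If $k$ is finite, then $Z(k)\ne\emptyset$.
\end{enumerate}
\end{corollary}

\begin{proof}
Denote the variables of $S$ by $z_1,\dots,z_N$ and their weights by $\omega_1,\dots,\omega_N$.

(1) We may assume that $k=\cl k$. Adjoin a variable $u$ of weight $1$, and put
$$\widetilde G_a=u^{w_a}G_a(u^{-\omega_1}z_1,\dots,u^{-\omega_N}z_N),\qquad T=S[u]/(\widetilde G_a:a\in\mA).$$
The polynomial $\widetilde G_a$ is weighted homogeneous and congruent to $P_a$ modulo $u$. By Proposition \ref{prop:main} (2), $u$ and the $\widetilde G_a$ form a regular sequence at the origin, with strongly $F$-regular quotient. So at the origin $T$ is a complete intersection in which $u$ is a nonzerodivisor, and it is strongly $F$-regular there by Theorem \ref{thm:HH} (3).

The locus where $T$ is not strongly $F$-regular is closed and stable under the action of $k^\times$. The weights are positive, so this locus would contain the origin if it were nonempty. Thus $T$ is strongly $F$-regular everywhere. It is normal with connected spectrum, so it is a domain, and its dimension is $N+1-\#\mA$. Now (1) follows from Theorem \ref{thm:HH} (2) and the isomorphism $T[1/u]\cong\mathcal O(Z)[u,u^{-1}]$.

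(2) We use Chevalley's summation, in the form familiar from \cite{Al}. Let $q=\#k$. By Proposition \ref{prop:main} (1) and Lemma \ref{lem:Fedder} (1), applied over $\cl k$, we have $P^{q-1}\notin\fm^{[q]}$. So some monomial $z^\gamma$ with all $\gamma_i\le q-1$ has a coefficient $\kappa\neq0$ in $P^{q-1}$. Consider
$$H=\prod_iz_i^{\,q-1-\gamma_i}\cdot\prod_{a\in\mA}\big(G_a^{q-1}-1\big).$$
No monomial of $H$ has larger weight than $\prod_iz_i^{q-1}$, and the coefficient of the latter is $\kappa$. A monomial has nonzero sum over $k^N$ only if all its exponents are positive multiples of $q-1$. Hence $\sum_{z\in k^N}H(z)=(-1)^N\kappa\ne0$. At a point where $H\neq0$, every $G_a$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:main}]
For $L=D$ and $s=2^{r+1}-1$, condition \eqref{eq:local} is \eqref{eq:bound}. The rank is unchanged by field extensions. So by Lemma \ref{lem:degeneration}, Corollary \ref{cor:perturb} applies to every fiber of $\Phi$. Finally, a morphism of affine spaces all of whose fibers have the expected dimension is flat.
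\end{proof}

\subsection{Maps over finite fields}

Since linear forms are allowed among the $f_j$, we can prescribe some coordinates of a solution.

\begin{corollary}
Let $X\subset\P^{n-1}$ be a smooth hypersurface of degree $d\geq 2$ over a finite field $k$ of characteristic $p>d$. If $n\ge2^{r+1}(d^{r+1}+r+1)\,p/(p-d+1)$, then for every $e\ge1$ there is a $k$-morphism $\P^r\to X$ given by forms of degree $e$ without common zeros.
\end{corollary}

\begin{proof}
Apply Theorem \ref{B} to the equation of $X$ and the first $r+1$ coordinate functions, with right hand sides $0,1,t_1^e,\dots,t_r^e$. Then homogenize.
\end{proof}

\section{Splitting a polar system}\label{sec:proof}

The goal of this section is to prove Proposition \ref{prop:main}, whose notation and hypotheses we keep. Put $B=\rk(f)$. We may assume that $\mA\neq\emptyset$. We may also assume that $\mA_v\ne\emptyset$ for all $v$, by counting the other blocks among the further variables.

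\subsection{The Jacobian matrix at a vertex}

Fix $v\in A$, and let $\nabla_v$ denote the gradient in the block $x_v$. Let $S_v$ be the polynomial ring in the blocks indexed by $\st(v)$, and let $Y_v$ be its spectrum.

\begin{lemma}\label{lem:rank}
For every nonzero $\lambda\in k^{\mA_v}$, the zero locus of $\sum_a\lambda_a\nabla_vP_a$ has codimension at least $B$ in $Y_v$.
\end{lemma}

\begin{proof}
Give the blocks positive integer weights such that, among the $\alpha$ for which some $\lambda_{(j,\alpha)}$ is nonzero, a single one has the largest weight. For this $\alpha$, put $g=\sum_j\lambda_{(j,\alpha)}f_j$. Each component of $\nabla_vg^{(\alpha)}$ is either zero or the part of highest weight of the corresponding component of $\sum_a\lambda_a\nabla_vP_a$. Passing to an initial ideal preserves dimension. So it is enough to treat the zero locus $Z$ of $\nabla_vg^{(\alpha)}$.

If $|\alpha|=1$, then $g$ is a nonzero linear form, since $B>0$, and $Z$ is empty. Otherwise $Z$ is a cone. Let $\beta$ be obtained from $\alpha$ by lowering $\alpha_v$ by $1$, so that $\nabla_vg^{(\alpha)}=(\nabla g)^{(\beta)}$. On the diagonal $\A^n\subset Y_v$, where all blocks are equal to $y$, this restricts to
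$$\frac{|\beta|!}{\prod_{v'}\beta_{v'}!}\ \nabla g(y).$$
The multinomial coefficient is nonzero because $|\beta|<p$. So $Z$ meets the diagonal in a set of dimension at most $n-B$. Every component of $Z$ meets the diagonal at the origin, and therefore has codimension at least $B$.
\end{proof}

Put $R=\#\mA_v$, so that $R\le L\le B$. On $\P^{R-1}\times Y_v$, the $n$ components of $\sum_a\lambda_a\nabla_vP_a$ are sections of a line bundle. By Lemma \ref{lem:rank}, their common zero locus has codimension at least $B$. By prime avoidance, the same is true for $B$ general linear combinations of them. These correspond to derivations $\partial_1,\dots,\partial_B$ with constant coefficients in the block $x_v$. Define
$$J_v=(\partial_lP_a)_{a\in\mA_v,\ 1\le l\le B},$$
and let $I_v\subset S_v$ be its ideal of $R\times R$ minors. The zero set of $I_v$ is the projection to $Y_v$ of the zero locus of the $B$ chosen sections. Hence $I_v$ has height at least $B-R+1$.

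For $\mu\in\N^{\mA}$, write $P^\mu=\prod_aP_a^{\mu_a}$.

\begin{lemma}\label{lem:key}
Let $\mu\in\{0,\dots,p-1\}^{\mA}$. If $P^\mu\notin\fm^{[p]}$, then $I_vP^\mu\not\subset\fm^{[p]}$.
\end{lemma}

\begin{proof}
The polynomial $P^\mu$ is homogeneous of degree at most $L(p-1)$ in each block. Expand it as a sum of monomials in the variables outside $S_v$, with coefficients in $S_v$. These coefficients are forms of degree at most $sL(p-1)$. Let $\fm_v=\fm\cap S_v$. Since $P^\mu\notin\fm^{[p]}$, some monomial with all exponents less than $p$ has a coefficient $g\notin\fm_v^{[p]}$.

If $I_vP^\mu\subset\fm^{[p]}$, then $I_vg\subset\fm_v^{[p]}$. Lemma \ref{lem:EN} with $\delta=d-1$, together with \eqref{eq:local}, now gives
$$\deg g\ \ge\ B(p-d+1)-(R-1)p\ >\ (s+1)Lp-Lp\ =\ sLp,$$
which is a contradiction.
\end{proof}

\subsection{Proof of the main proposition}

\begin{proof}[Proof of Proposition \ref{prop:main}]
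\textit{Step 1.} Suppose that (1) fails. Choose $\mu\in\{0,\dots,p-1\}^{\mA}$ with $P^\mu\in\fm^{[p]}$ and $\sum_a\mu_a$ minimal. Then $\mu\ne0$. Pick $a_0$ with $\mu_{a_0}>0$, and $v$ with $a_0\in\mA_v$. For $a\in\mA_v$, put $g_a=\mu_aP^\mu/P_a$ if $\mu_a>0$, and $g_a=0$ otherwise; here $P^\mu/P_a$ means that the exponent of $P_a$ is lowered by $1$. Applying the derivations attached to $v$ gives
$$\sum_{a\in\mA_v}g_a\,\partial_lP_a=\partial_l(P^\mu)\in\fm^{[p]}\qquad(1\le l\le B).$$
By Cramer's rule, $I_vg_a\subset\fm^{[p]}$ for all $a\in\mA_v$. But $\mu_{a_0}$ is invertible in $k$, and $P^\mu/P_{a_0}\notin\fm^{[p]}$ by minimality. This contradicts Lemma \ref{lem:key}, and proves (1).

\textit{Step 2.} List the $P_a$ as $P_1,P_2,\dots$. The element $P_i(P_1\cdots P_{i-1})^{p-1}$ divides $P^{p-1}$, so it does not lie in $\fm^{[p]}$. By Lemma \ref{lem:Fedder} (2), $P_i$ splits in $S_\fm/(P_1,\dots,P_{i-1})$, and is therefore a nonzerodivisor there. So the sequence is regular.

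\textit{Step 3.} List the elements of $A$ as $v_0,\dots,v_{\nu-1}$. By (1) and Lemma \ref{lem:key}, each $J_{v_i}$ has a maximal minor $h_i$ with $h_iP^{p-1}\notin\fm^{[p]}$. Put $h=\prod_ih_i^{p^i}$ and $q=p^\nu$. By Lemma \ref{lem:Fedder} (1),
$$hP^{q-1}=\prod_i\big(h_iP^{p-1}\big)^{p^i}\notin\fm^{[q]}.$$
Hence $h$ splits in $T=S_\fm/(P_a:a\in\mA)$.

We claim that the differentials $dP_a$ are linearly independent at every point where $h\ne0$. Indeed, a nontrivial relation $\sum_a\lambda_a\,dP_a=0$ involves some element of some $\mA_{v_i}$. Its part in the block $x_{v_i}$ gives a nontrivial relation among the rows of $J_{v_i}$, so $h_i$ vanishes at the point.Thus $T[1/h]$ is regular, and $T$ is strongly $F$-regular by Theorem \ref{thm:HH} (1). This proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Comparison with characteristic zero}\label{sec:zero}

In this section $k$ is algebraically closed of characteristic zero.

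\subsection{Reduction modulo primes}

We use two known results.
\begin{enumerate}
\item[(a)] If a $k$-variety has a model over a finitely generated subring of $k$ whose closed fibers are strongly $F$-regular, then it has rational singularities \cite{Sm}.
\item[(b)] A Gorenstein variety with rational singularities has canonical singularities \cite[Corollary 5.24]{KM}. If it is also projective with ample anticanonical bundle, then it is rationally connected \cite{Zh}.
\end{enumerate}

\begin{proposition}\label{prop:zero}
Let $(G_a)$ be a perturbation of a polar system of load at most $L$ and valence at most $s$. If $\rk(f)>(s+1)L$, then the $G_a$ define an integral scheme of codimension $\#\mA$ with rational singularities.
\end{proposition}

\begin{proof}
Choose a finitely generated subring $\Lambda\subset k$ containing the coefficients of the $f_j$ and the $G_a$. The nontrivial linear combinations $g$ of the $f_j$ of a given degree are parametrized, up to scalars, by a projective space over $\Lambda$. The locus there on which $\nabla g=0$ has codimension less than $\rk(f)$ is closed. For degree at least $2$, this follows from semicontinuity of fiber dimension at the vertex of the cone $\nabla g=0$. For degree $1$, it is the locus $g=0$. So after localizing $\Lambda$, the rank does not drop at any of its points.

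After inverting finitely many primes, we have $p>d$ and \eqref{eq:local} at every closed point of $\operatorname{Spec}\Lambda$. By Corollary \ref{cor:perturb} (1), the closed fibers are geometrically integral, strongly $F$-regular, and of codimension $\#\mA$. Geometric integrality and dimension pass to the generic fiber by constructibility, and (a) gives the rest.
\end{proof}

\subsection{Maps from projective space}

\begin{theorem}\label{thm:zero}
If $\rk(f)>2^{r+1}D$, then $\mQ_e$ is a Fano complete intersection with canonical singularities. It is rationally connected, and $\Mor_e(\P^r,X)$ is dense in it.
\end{theorem}

\begin{proof}
Let $A$ be as in Example \ref{ex} (1). By Lemma \ref{lem:degeneration} and Proposition \ref{prop:zero}, the cone $\mM_e$ is an integral complete intersection with rational singularities. Hence so is $\mQ_e$. The bound on the load shows that the degrees of the equations add up to at most $D\cdot\#A$. This is less than the number $n\cdot\#A$ of variables. So $\mQ_e$ is Fano, and (b) applies.

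It remains to see that the open subscheme $\Mor_e(\P^r,X)$ is nonempty. For this it suffices to find an $r$-plane in $X$. Let $W\subset k^n$ be a subspace of dimension $i\le r$ on which $f$ vanishes. The condition that $f$ vanish on $W+ky$ is given by
$$\sum_j\binom{d_j-1+i}{i}\le D$$
homogeneous equations of positive degree in $y$. Since $n-i>D$, they have a nonzero solution in any complement of $W$. The $r$-plane is obtained by induction on $i$.
\end{proof}

\subsection{Maps with prescribed boundary values}

\begin{theorem}\label{thm:cube}
Let $r\ge1$ and $e\ge2$, and suppose that $\rk(f)>2^r(3^r+1)D$. Then $\mC_e\to\mB_e$ is a dominant morphism of integral schemes, and its geometric generic fiber is integral and rationally connected.
\end{theorem}

\begin{proof}
\textit{Step 1.} We first compactify the fibers. Let $A=\{0,\dots,e\}^r$ and $A^\circ=\{1,\dots,e-1\}^r$. The scheme $\mC_e$ is defined by the $F_{j,m}$ with $m\in\{0,\dots,d_je\}^r$. Put
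$$\kappa(j,m)=\min\{d_j,\ m_1,\dots,m_r,\ d_je-m_1,\dots,d_je-m_r\}.$$
For a multiset $\alpha$ in \eqref{eq:coef}, let $\iota(\alpha)$ be the number of its points in $A^\circ$, counted with multiplicity. Then $\iota(\alpha)\le\kappa(j,m)$.

Sections of $\mathcal O(e,\dots,e)$ on $\partial\square$ lift to $\square$, since $H^1(\square,\mathcal O(e-2,\dots,e-2))=0$. The kernel of restriction is spanned by the $t^v$ with $v\in A^\circ$, and likewise with $d_je$ in place of $e$. So $\mB_e$ is defined, in the blocks $x_v$ with $v\notin A^\circ$, by the $F_{j,m}$ with $\kappa(j,m)=0$.

Adjoin a variable $y$, and let $\mN$ be the scheme defined by all the polynomials
$$G_{j,m}=\sum_\alpha y^{\kappa(j,m)-\iota(\alpha)}f_j^{(\alpha)}.$$
Here $G_{j,m}$ is homogeneous of degree $\kappa(j,m)$ in $y$ and the blocks indexed by $A^\circ$. The fibers of $\mN\to\mB_e$ are thus cones, and in particular this map is surjective. The locus $y=1$ in $\mN$ is $\mC_e$, and the locus $y\ne0$ is isomorphic to $\mC_e\times\mathbb G_m$.

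\textit{Step 2.} We show that $(G_{j,m})$ is a perturbation of a polar system. Call $\alpha$ \emph{tight} if each coordinate varies by at most $1$ on it. Among the multisets in \eqref{eq:coef}, the tight ones are those that minimize $\sum_v\alpha_v\|v\|^2$.

There is a tight $\alpha$ with $\iota(\alpha)=\kappa(j,m)$. Indeed, write $m_i$ as a sum of $d_j$ integers that differ by at most $1$. Exactly $\min\{d_j,m_i,d_je-m_i\}$ of them lie in $\{1,\dots,e-1\}$. List these first, and use the list for the $i$-th coordinates of the points of $\alpha$.

Choose $\eta:A\to\Z$ such that $\sum_v\alpha_v\eta(v)$ takes distinct values on the multisets of size at most $d$. Give $y$ weight $1$, and put
$$w(v)=C_0+C_1\cdot 1_{A^\circ}(v)-C_2\|v\|^2+\eta(v),\qquad C_0\gg C_1\gg C_2\gg0 .$$
Then a single $\alpha$ contributes the term of highest weight to $G_{j,m}$, and it is tight with $\iota(\alpha)=\kappa(j,m)$. So we have a perturbation of a polar system. Tightness bounds the valence by $3^r$. It also shows that $\alpha_v>0$ forces $|m_i-d_jv_i|<d_j$ for all $i$. The load is therefore at most $\sum_jd_j(2d_j-1)^r\le2^rD$.

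By Proposition \ref{prop:zero}, $\mN$ is an integral complete intersection with rational singularities. In particular $\mC_e$ is integral. The same proposition, applied to the equations with $\kappa(j,m)=0$, shows that $\mB_e$ is an integral complete intersection.

\textit{Step 3.} Let $E$ be the function field of $\mB_e$. The generic fiber $\mN_E$ is integral with rational singularities, and $y$ is a nonzerodivisor on it. Comparing the dimensions of $\mN$ and $\mB_e$ shows that it is the complete intersection of the $G_{j,m}$ with $\kappa(j,m)\ge1$. The cone $\mN_{\cl E}$ again has rational singularities. So it is normal and connected, and hence integral.

The degrees of its equations add up to at most
$$\sum_jd_j(d_je-1)^r\ \le\ 2^rD\,(e-1)^r\ <\ n\cdot\#A^\circ .$$
Its projectivization is therefore Fano, and it is rationally connected by (b). The geometric generic fiber of $\mC_e\to\mB_e$ is the dense open subset $y\neq0$ of this variety.
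\end{proof}

\end{document}
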